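\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\n}{\noindent}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Ell}{\mathrm{Ell}}
\newcommand{\ep}{\epsilon}

\title{$K$-equivalence of Log-Terminal Pairs and\\ Chern Numbers beyond the Elliptic Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all Chern numbers of log-terminal pairs that are invariant under
$K$-equivalence. The complex elliptic genus accounts for them in dimension at most two, and in
every dimension when the log discrepancies are integers not exceeding $17$. Both bounds are sharp.
For threefolds, the additional invariants of prime level are counted by the newforms of weight two
whose central $L$-value vanishes.
\end{abstract}

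\bigskip
\centerline{\bf \S1 Introduction and Statements}\medskip

\n By the theorems of Totaro \cite{Totaro} and Wang \cite{Wang}, a combination of Chern numbers of
smooth complex projective varieties is invariant under $K$-equivalence exactly when it comes from
the complex elliptic genus. Wang, and Borisov and Libgober \cite{BL}, extended this genus to
log-terminal singularities by integrating over a resolution. The extension does not settle the
classification problem for singular varieties. A resolution with its exceptional divisors has many
more Chern numbers than a smooth variety, and the theorems just quoted control an invariant only
through its values on smooth varieties. Borisov and Libgober expressed the hope that the elliptic
genus would be an invariant of a cobordism theory of singular spaces.

In this paper we compute the rational cobordism ring of log-terminal pairs modulo $K$-equivalence.
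The ring of Totaro and Wang is the first step of a filtration on it, and the later steps are
governed by the modular curves $X_1(N)$.

Fix an integer $m\ge1$. A {\it pair} is a smooth complex projective variety $Y$ with a divisor
$$\Delta=\sum\nolimits_i(1-a_i/m)D_i$$
whose support has simple normal crossings. The {\it labels} $a_i$ are positive integers, and
$a_i/m$ is the log discrepancy of $D_i$. Two birational pairs are {\it $K$-equivalent} if
$K+\Delta$ pulls back to the same divisor on a common resolution. Every log-terminal variety or
pair of index dividing $m$ yields a $K$-equivalence class of pairs by log resolution.

A {\it Chern number} is a linear combination of integrals of monomials in the classes $c_j(Y)$ and
$\sum_{a_i=a}D_i^j$, $a\ne m$. Infinite combinations are allowed, since only finitely many terms
are nonzero on a given pair. Let $R$ be the $\Q$-algebra spanned by all pairs, modulo the
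combinations on which every Chern number vanishes and modulo differences of $K$-equivalent pairs.
It is graded by dimension, which we also call weight. The $K$-invariant Chern numbers are the linear
functionals on its graded pieces.

Given series $\phi_a(x)=x^{-1}+\cdots$ for $a\ge1$, put $Q_a(x)=x\phi_a(x)$ and
\begin{equation}\label{class}
\cC(Y,\Delta)=\prod\nolimits_jQ_m(x_j)\,\prod\nolimits_i\frac{Q_{a_i}(D_i)}{Q_m(D_i)},
\end{equation}
where the $x_j$ are the Chern roots of $T_Y$. The elliptic genus $\Ell$ of \cite{Wang,BL} is, up to
normalization, the integral of this class for
$$\phi_a(x)=e^{akx}\frac{\sigma(x+az)}{\sigma(x)\sigma(az)},$$
with $\sigma$ the Weierstrass function. It is a function of $k$, $z$ and the lattice.

To state the answer we need graded $\Q$-algebras $B_N$, $N\ge1$. The generators are $g_2,g_3$, of
weights $4,6$, and $\zeta_a,p_a,p'_a$, of weights $1,2,3$, for nonzero $a\in\Z/N$. The relations
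say that $\zeta_a$ and $p_a'$ are odd in $a$, that $p_a$ is even, that $P_a=(p_a,p'_a)$ lies on the
cubic $v^2=4u^3-g_2u-g_3$, and that for nonzero $a,b,c$ with $a+b+c=0$ a line of slope
$-2(\zeta_a+\zeta_b+\zeta_c)$ cuts out $P_a+P_b+P_c$. Explicitly, with
$\ell(u)=p'_a-2(\zeta_a+\zeta_b+\zeta_c)(u-p_a)$,
\begin{equation}\label{line}
\begin{gathered}
\ell(p_b)=p'_b,\qquad \ell(p_c)=p'_c,\\
4u^3-g_2u-g_3-\ell(u)^2=4(u-p_a)(u-p_b)(u-p_c).
\end{gathered}
\end{equation}
Give $k$ weight $1$ and $\ep$ weight $-1$.\par\medskip

\n{\bf Theorem A} (All $K$-invariant Chern Numbers) {\it There are graded ring homomorphisms
$\rho_N:R\to B_N[k](\!(\ep)\!)$, $N\ge1$, of which $\rho_1$ is the Laurent expansion of $\Ell$ in
$z=\ep$. The polar parts of the others give an exact sequence
$$0\longrightarrow R_1\longrightarrow R\longrightarrow
\bigoplus_{N\ge2}\ep^{-1}B_N[k][\ep^{-1}]\longrightarrow0,$$
where $R_1$ is a polynomial ring on generators of weights $1,2,3,4$ on which $\Ell$ is injective.
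Thus the $K$-invariant Chern numbers are exactly the linear combinations of the coefficients of
$\Ell$ and of the polar coefficients of the $\rho_N$, $N\ge2$.}\par\medskip

For $m=1$ the subring $R_1$ is spanned by the smooth varieties, and it is the quotient of the
complex cobordism ring found by Totaro and Wang. Next we determine which invariants are new. Let
$J_N$ be the nilradical of $B_N$, and $J_{N,w}$ its part of weight $w$.\par\medskip

\n{\bf Theorem B} (Kernel of the Elliptic Genus) {\it The kernel of $\Ell$ on $R$ is the
nilradical of $R$, and the polar parts map it isomorphically onto
$\bigoplus_{N\ge2}\ep^{-1}J_N[k][\ep^{-1}]$. In particular, every $K$-invariant genus of pairs
with values in a field factors through the elliptic genus.}\par\medskip

\n{\bf Theorem C} (Range of the Totaro--Wang Characterization) {\it
\begin{itemize}
\item[\rm(1)] In dimension at most two, $\Ell$ determines every $K$-invariant Chern number.
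\item[\rm(2)] Let $\max(2,m)\le M\le17$. In every dimension, a Chern number of pairs with labels
at most $M$ is invariant under $K$-equivalence among such pairs if and only if it is a linear
combination of coefficients of $\Ell$.
\item[\rm(3)] For $m=1$ and $M=18$, this fails in every dimension $n\ge3$.
\item[\rm(4)] In dimension three the kernel of $\Ell$ is $\bigoplus_NJ_{N,2}$. For a prime
$N\ge5$, the dimension of $J_{N,2}$ is the number of newforms $f\in S_2(\Gamma_1(N))$ with
$L(f,1)=0$.
\end{itemize}}

The new invariants are already visible without any boundary divisor.\par\medskip

\n{\bf Theorem D} (Log-Terminal Varieties) {\it For every $n\ge3$ there are finite disjoint unions
$X$ and $X'$ of log-terminal projective $n$-folds with $\Ell(X)=\Ell(X')$ that are distinguished by
a $K$-invariant Chern number. This number is defined on all log-terminal pairs, of every index. For
$n=3$ the singularities of $X$ and $X'$ can be taken isolated and toric.}\par\medskip

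The proof of Theorem A has two steps. First, $R$ is the universal ring for Fay's identity. The
invariance half of this statement is the argument of \cite{Wang,BL}, carried out over an arbitrary
ring. Second, the universal solution has a partial fraction decomposition, with one summand for
each order of torsion of $z$. The summand has coefficients in $B_N$, whereas the elliptic genus
sees only the image of $B_N$ in modular forms.

That image is, for $N\ge5$, the ring of toric modular forms of Borisov and Gunnells \cite{BG}, who
discovered its relation with Manin symbols and with $L(f,1)$. For prime $N$, Borisov, Gunnells and
Popescu \cite{BGP} showed that the weight two relations of $B_N$ cut out $X_1(N)$; Proposition 5.1
is a set-theoretic counterpart for all $N$. The reading of weight one Eisenstein series as slopes
is developed by Khuri-Makdisi \cite{KM}, and solutions of Fay's identity were studied by
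Polishchuk \cite{Po}. Modular symbols also give birational invariants in the equivariant theory of
Kontsevich, Pestun and Tschinkel \cite{KPT}. Totaro's theorem has been extended to perfect fields
\cite{LYZ}, and the change of variables formula to compact complex manifolds \cite{HL}. We do not
know of an earlier classification for singular varieties or pairs.\\

\centerline{\bf \S2 Blowing-Up and the Cobordism Ring of Pairs}\medskip

Let $\Omega$ be the polynomial ring over $\Q$ on the coefficients of the $\phi_a$, the coefficient
of $x^{j-1}$ having weight $j$. Put $\Phi(Y,\Delta)=\int_Y\cC(Y,\Delta)\in\Omega$, and write
$\log Q_a=\sum_jt_{a,j}x^j$. In $\log\cC$ the coefficient of $t_{a,j}$ is $\sum_{a_i=a}D_i^j$ for
$a\ne m$. The coefficient of $t_{m,j}$ is $\sum_l x_l^j$ minus the sum of these. Hence the Chern
numbers are exactly the linear functionals on $\Omega$, applied to $\Phi$.

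Modulo decomposables, $\Phi(\PP^n)=(n+1)t_{m,n}$, and $\PP^n$ with a hyperplane of label $a$ gives
$nt_{m,n}+t_{a,n}$. So $\Phi$ identifies the ring of pairs modulo Chern numbers with $\Omega$. For
$M\ge m$, the pairs with labels at most $M$ span the subring $\Omega_M$ generated by the
coefficients of $\phi_1,\dots,\phi_M$.

For labels $a_1,\dots,a_r$ with sum $a_0$, put
$$F_{a_1,\dots,a_r}(y_1,\dots,y_r)=\sum_{j=1}^r\phi_{a_0}(y_j)\prod_{i\ne j}\phi_{a_i}(y_i-y_j)
-\prod_{i=1}^r\phi_{a_i}(y_i).$$
The residues cancel, so this is a power series. The equation $F_{a,b}=0$ is {\it Fay's identity}
\begin{equation}\label{fay}
\phi_a(x)\phi_b(y)=\phi_{a+b}(x)\phi_b(y-x)+\phi_{a+b}(y)\phi_a(x-y).
\end{equation}

\n{\bf Lemma 2.1} {\it Let $\pi:\tilde Y\to Y$ blow up a connected smooth center $\iota:Z\to Y$ of
codimension $r$ having normal crossings with $\Delta$, and let
$K_{\tilde Y}+\tilde\Delta=\pi^*(K_Y+\Delta)$. Let $D_1,\dots,D_s$ be the components containing
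$Z$, and put $a_i=m$ for $s<i\le r$. Write the Chern roots of $N_{Z/Y}$ as $n_1,\dots,n_r$, with
$n_i=D_i|_Z$ for $i\le s$. Then
$$\pi_*\cC(\tilde Y,\tilde\Delta)-\cC(Y,\Delta)
=\iota_*\big(F_{a_1,\dots,a_r}(n_1,\dots,n_r)\,\cC(Z,\Delta_Z)\big),$$
where $\Delta_Z$ is cut out by the remaining components.}\par\medskip

\n{\it Proof.} The exceptional divisor $E$ has label $a_0=a_1+\dots+a_r$. The formula for the Chern
classes of a blowing-up \cite[\S15.4]{Fulton} gives
$\cC(\tilde Y,\tilde\Delta)=H(E)\,\pi^*\cC(Y,\Delta)$ with
$$H(t)=Q_{a_0}(t)\prod\nolimits_{i=1}^r\frac{Q_{a_i}(n_i-t)}{Q_{a_i}(n_i)}.$$
Here $H(E)-1$ is divisible by $E$ and is read as a class pushed forward from $E$. Integration along
$E=\PP(N_{Z/Y})\to Z$ sends $G(E|_E)$ to $\sum_jG(n_j)/\prod_{i\ne j}(n_i-n_j)$. Therefore
$$\pi_*(H(E)-1)=\iota_*\sum_j\frac{H(n_j)-1}{n_j\prod_{i\ne j}(n_i-n_j)}
=\iota_*\frac{F_{a_1,\dots,a_r}(n)}{\prod_iQ_{a_i}(n_i)},$$
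where we used $\sum_j1/\big(n_j\prod_{i\ne j}(n_i-n_j)\big)=1/\prod_in_i$. Finally,
$\cC(Y,\Delta)|_Z=\cC(Z,\Delta_Z)\prod_iQ_{a_i}(n_i)$. \hfill QED\par\medskip

\n{\bf Proposition 2.2} {\it $R$ is the quotient of $\Omega$ by the coefficients of all $F_{a,b}$.
If $\max(a+b,m)\le M$, the coefficients of $F_{a,b}$ lie in the ideal of $\Omega_M$ spanned by
differences of $K$-equivalent pairs with labels at most $M$.}\par\medskip

\n{\it Proof.} Such differences span an ideal, because $K$-equivalence is preserved by products.
Take $Y=\PP^{i+1}\times\PP^{j+1}$ with a hyperplane of label $a$ from the first factor and one of
label $b$ from the second, and blow up their intersection. By Lemma 2.1, $\Phi$ changes by the
coefficient of $x^iy^j$ in $F_{a,b}$ plus an $\Omega_M$-combination of coefficients of lower degree.
Induction on $i+j$ gives the second assertion.

Conversely, assume (\ref{fay}) for all $a,b$. Then all $F_{a_1,\dots,a_r}$ vanish, by induction on
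$r$. Indeed, multiply the identity for $r-1$ by $\phi_{a_r}(y_r)$ and apply (\ref{fay}) to each
$\phi_{a_0-a_r}(y_j)\phi_{a_r}(y_r)$. The terms containing $\phi_{a_0}(y_r)$ are summed by the
identity for $r-1$ at the arguments $y_i-y_r$. So $\Phi$ is unchanged by the blowing-ups of
Lemma 2.1.

Given two $K$-equivalent pairs, choose a common open set $U$ disjoint from the boundaries. After
such blowing-ups, the complement of $U$ is a simple normal crossing divisor on both sides. The weak
factorization theorem \cite[Theorem 0.3.1]{AKMW} joins the two sides by blowing-ups and
blowing-downs whose centers have normal crossings with the complement of $U$. Every intermediate
variety is projective over one of the ends, so its labels are positive integers. Hence the two
values of $\Phi$ agree. \hfill QED\\

\centerline{\bf \S3 The Functional Equation}\medskip

Call a series over a $\Q$-algebra {\it elliptic} if it has the form
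$$\phi(x)=\frac1{\sigma(x)}\exp\Big(\zeta x-\sum\nolimits_{j\ge2}p^{(j-2)}\frac{x^j}{j!}\Big).$$
Here $\zeta,p,p',g_2$ are parameters, $g_3=4p^3-g_2p-p'^2$, and $\sigma\in\Q[g_2,g_3][\![x]\!]$ is
the Weierstrass series. The $p^{(j)}$ are the polynomials $p,\,p',\,6p^2-g_2/2,\dots$ expressing the
derivatives of $\wp$. The series $e^{\kappa x}\sigma(x+z)/\sigma(x)\sigma(z)$ is elliptic, with
$\zeta=\kappa+\sigma'(z)/\sigma(z)$ and $(p,p')=(\wp(z),\wp'(z))$.

The four parameters and the coefficients of weights $1,\dots,4$ determine each other polynomially.
We use this to define $\zeta_a,p_a,p'_a$ for any series $\phi_a$. For an elliptic series, passing to
$-\phi(-x)$ changes the signs of $\zeta$ and $p'$, and passing to $e^{\kappa x}\phi(x)$ adds
$\kappa$ to $\zeta$.

It is classical that (\ref{fay}) holds for the three series
$e^{\kappa x}\sigma(x+z)/\sigma(x)\sigma(z)$ with $(\kappa,z)$ equal to $(\kappa_a,z_a)$,
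$(\kappa_b,z_b)$ and their sum. We call these the {\it classical solutions}.\par\medskip

\n{\bf Lemma 3.1} {\it The universal $\Q$-algebra $T$ for three series $\phi_a,\phi_b,\phi_{a+b}$
satisfying {\rm(\ref{fay})} is the polynomial ring on
$\zeta_a,\zeta_b,\zeta_{a+b},p_a,p_b,p'_a$. The classical solutions are Zariski dense in its
spectrum. Over any $\Q$-algebra, {\rm(\ref{fay})} holds if and only if the three series are
elliptic with the same $g_2,g_3$ and {\rm(\ref{line})} holds with
$(\zeta_c,p_c,p'_c)=(-\zeta_{a+b},p_{a+b},-p'_{a+b})$.}\par\medskip

\n{\it Proof.} Let $\alpha,\beta,\gamma$ be the coefficients of $x^j$ in the three series. Modulo
decomposables, (\ref{fay}) reads
$$\alpha\,\frac{x^j-(x-y)^j}{y}+\beta\,\frac{y^j-(y-x)^j}{x}+\gamma\,\frac{x^j-y^j}{x-y}=0.$$
With $\beta'=(-1)^{j-1}\beta$, this says that
$(-1)^i\big(\binom j{i+1}\alpha+\binom ji\beta'\big)+\gamma=0$ for $0\le i<j$. For $j=1$ we get
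$\alpha+\beta+\gamma=0$, and for $j=2$ we get $\alpha=\beta=-\gamma$. For $j\ge3$, the equations
with $i=0,1,2$ give $\beta'=-j\alpha/2=-(j-1)\alpha/3$, so all three vanish. Hence the six listed
elements generate $T$.

Put $\lambda=\zeta_{a+b}-\zeta_a-\zeta_b$. For general values of the six elements, the points
$(p_a,p'_a)$ and $(p_b,\,p'_a+2\lambda(p_b-p_a))$ lie on a unique Weierstrass cubic, which is smooth.
By the addition theorem for $\sigma'/\sigma$, a classical solution takes these values. So $T$ is a
polynomial ring and the classical solutions are dense.

The conditions in the last assertion hold for classical solutions, hence in $T$. The universal ring
for those conditions therefore maps onto $T$. It is generated by the same six elements, so the map
is an isomorphism. \hfill QED\par\medskip

In particular, the following classical identities hold in $T$:
\begin{equation}\label{three}
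\begin{gathered}
\lambda^2=p_a+p_b+p_{a+b},\qquad 2\lambda(p_a-p_b)=p'_a-p'_b,\\
2\lambda(p'_a+p'_b)=4(p_a^2+p_ap_b+p_b^2)-g_2.
\end{gathered}
\end{equation}
Moreover, $B_N$ is the universal ring for elliptic series $\psi_a$, $0\ne a\in\Z/N$, that have the
same cubic and satisfy $\psi_{-a}(x)=-\psi_a(-x)$ and (\ref{fay}) whenever $a,b,a+b\ne0$.\\

\centerline{\bf \S4 Expansions at Torsion Points, Proof of Theorem A}\medskip

Over $B_N$, put $s_a=\sigma\psi_a$ if $N\nmid a$, and $s_a=\sigma$ if $N\mid a$. Define
\begin{equation}\label{rho}
\rho_N(\phi_a)(x)=e^{akx}\,\frac{s_a(x+a\ep)}{\sigma(x)\,s_a(a\ep)}.
\end{equation}
The coefficients lie in $B_N[k](\!(\ep)\!)$, and they have no pole in $\ep$ unless $N\mid a$.

We check that these series satisfy (\ref{fay}). According as none, one or all of $a,b,a+b$ are
divisible by $N$, the required identity is the image of one over $T$, over $\Q[\zeta,p,p',g_2]$, or
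over $\Q[g_2,g_3]$. These are polynomial rings, so it suffices to check it at classical points.
There each $s_a$ is a constant multiple of $e^{\kappa_ax}\sigma(x+z_a)$, with $(\kappa,z)$ additive
on the triple, and (\ref{rho}) is again a classical solution. By Proposition 2.2, $\rho_N$ is
defined on $R$. Clearly $\rho_1$ is the expansion of $\Ell$.

For $N\ge2$, let $R_N$ be the quotient of $\Omega_N$ by the equations (\ref{fay}) with $a+b\le N$.
Let $R_1=\Q[\zeta_1,p_1,p'_1,g_2]$ be the universal ring for one elliptic series $\phi_1$. By
Lemma 3.1, all the series over $R_N$ are elliptic with the same cubic, and $R$ is the direct limit
of the $R_N$. The elliptic genus is injective on $R_1$, since
$k+\sigma'/\sigma,\ \wp,\ \wp',\ g_2$ are algebraically independent. Theorem A is the limit of the
following statement.\par\medskip

\n{\bf Proposition 4.1} {\it For every $N$ the polar parts give an exact sequence
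$$0\longrightarrow R_1\longrightarrow R_N\longrightarrow
\bigoplus_{2\le M\le N}\ep^{-1}B_M[k][\ep^{-1}]\longrightarrow0 .$$
In particular, $R_N\to R$ is injective.}\par\medskip

\n{\it Proof.} We use induction on $N$. Let $N\ge2$, and let $S$ be the image of $R_{N-1}$ in $R_N$.
By induction, $\rho_1,\dots,\rho_{N-1}$ are jointly injective on $R_{N-1}$, so $S\cong R_{N-1}$. It
remains to show that the polar part of $\rho_N$ is surjective on $R_N$ with kernel $S$.

Lemma 3.1 gives $R_N=S[\zeta_N]$. Consider the ideal
$$\mathfrak c=\{f\in S: f\zeta_N\in S\}$$
of $S$. For $0<a<N$, put $\ell_a=\zeta_a+\zeta_{N-a}$ and apply (\ref{three}) to the triple
$(a,N-a,N)$, for which $\lambda=\zeta_N-\ell_a$. The second and third identities show that
$p_a-p_{N-a}$ and $p'_a+p'_{N-a}$ lie in $\mathfrak c$. Subtracting the first identity for two values
$a,a'$ shows that $\ell_a-\ell_{a'}\in\mathfrak c$.

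Thus, modulo $\mathfrak c$, we may write $\ell_a=Nk$ with $k$ independent of $a$. The series
$\psi_a=e^{-akx}\phi_a$, $0<a<N$, then satisfy $\psi_{N-a}(x)=-\psi_a(-x)$. They satisfy (\ref{fay})
for $a+b<N$ by definition, and for $a+b>N$ by this symmetry. We obtain a surjection
$B_N[k]\to S/\mathfrak c$.

On the other hand, $\rho_N$ has no pole on $S$, while $\rho_N(\zeta_N)=1/(N\ep)+O(1)$. So the map
$S\to B_N[k]$, $f\mapsto\rho_N(f)|_{\ep=0}$, kills $\mathfrak c$. It sends $\phi_a$ to
$e^{akx}\psi_a$, so it is a left inverse of the surjection above. Hence $S/\mathfrak c\cong B_N[k]$.

Now write $r\in R_N\setminus S$ as $\sum_{j\le d}f_j\zeta_N^j$, with $f_j\in S$ and $d\ge1$ minimal.
Then $f_d\notin\mathfrak c$, so $\rho_N(r)$ has a pole of order exactly $d$. This identifies the
kernel. The elements $f\zeta_N^d$ realize every leading coefficient in every order, which gives
surjectivity. \hfill QED\par\medskip

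For later use we record (\ref{rho}) at $k=0$, modulo terms of weight at least three in $B_N$:
\begin{equation}\label{low}
\rho_N(Q_a)(x)\equiv
\begin{cases}
1+x/(a\ep),& N\mid a,\\[2pt]
1+\zeta_ax+\frac12(\zeta_a^2-p_a)x^2-a\ep\,p_ax,& N\nmid a.
\end{cases}
\end{equation}

\n{\bf Remark 4.2} Let $m=1$ and $N\ge2$, and put $\zeta_0=0$. Let $\mu$ be a functional on the
weight two part of $B_N$ that kills all $p_a$ and $\zeta_a^2$. By (\ref{low}), applying $\mu$ to the
residue of $\rho_N$ at $k=0$ gives the following $K$-invariant of threefold pairs, where
$D=\sum D_j$:
$$\sum_{N\mid a_i}\frac{D_i}{a_i}\cdot\Big(\sum_{j<l}\mu(\zeta_{a_j}\zeta_{a_l})\,D_jD_l
-(K_Y+D)\sum_j\mu(\zeta_1\zeta_{a_j})\,D_j\Big).$$
\medskip

\centerline{\bf \S5 Modular Points, Proof of Theorem B}\medskip

Take a lattice and a period $\omega$ such that $\omega/N$ has order $N$, and let $\eta$ be the
corresponding quasi-period. The series
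$$\psi_a(x)=e^{-a\eta x/N}\frac{\sigma(x+a\omega/N)}{\sigma(x)\sigma(a\omega/N)}$$
depend only on $a$ modulo $N$. They define a complex point of $B_N$, which we call a {\it modular
point}. Evaluation at modular points is a graded homomorphism from $B_N\otimes\C$ to the ring
$M_*(\Gamma_1(N))$ of modular forms. It sends $\zeta_a$ to $2\pi i$ times the Eisenstein series
$s_{a/N}$ of \cite{BG}. Comparing with (\ref{rho}), we find:
\begin{itemize}
\item[$(*)$] At a modular point, $\rho_N(r)$ is the Laurent expansion of $\Ell(r)$ at
$z=\omega/N+\ep$, with $k$ replaced by $k-\eta/N$.
\end{itemize}

\n{\bf Proposition 5.1} {\it Every complex point of $B_N$ is a limit of modular points. Hence
$J_N\otimes\C$ is the kernel of $B_N\otimes\C\to M_*(\Gamma_1(N))$.}\par\medskip

\n{\it Proof.} The case $N=1$ is clear, so let $N\ge2$. A complex point gives a cubic $C$ and points
$P_a$ in its affine part. The $\zeta_a$ are determined by the slopes of the lines (\ref{line}),
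because the difference of two choices is a homomorphism $\Z/N\to\C$. Let $H$ consist of $0$ and of
those $a$ for which $P_a$ is a smooth point of $C$. By (\ref{line}), $H$ is a subgroup and
$a\mapsto P_a$ embeds it in the group of smooth points.

If $C$ is smooth, the $P_a$ determine the slopes, and the point is modular. If $C$ is cuspidal, then
$H=0$ and all the generators vanish. This point is a limit of modular points under rescaling.

Let $C$ be nodal. After rescaling, the node is $(1/12,0)$, and the two branches have slopes $\pm1$.
For $0\ne a\in H$ and $b\notin H$, the line belonging to $(a,b,-a-b)$ joins $P_a$ to the node. So
$\zeta_{a+b}-\zeta_b$ is independent of $b$, and summing over a coset of $H$ shows that it is zero.

Put $\nu_a=\zeta_a+\frac12$ for $a\notin H$ and $\nu_a=0$ for $a\in H$. This is a function on
$(\Z/N)/H$. If $a,b,a+b\notin H$, the line is tangent to a branch. Consequently
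$\nu_{a+b}-\nu_a-\nu_b\in\{0,-1\}$ for all $a,b$, and the value is $-1$ when $a\notin H$ and
$a+b\in H$. If $a$ has order $e>1$ modulo $H$, adding $a$ to itself $e$ times gives
$e\nu_a\in\{1,\dots,e-1\}$. So $\nu_a$ is the fractional part of $a\alpha$, where $\alpha=\nu_1$ has
order $[\Z/N:H]$ in $\Q/\Z$.

Parametrize the smooth points of $C$ by $(\wp,\wp')$, with $\wp(x)=1/12+1/(4\sinh^2(x/2))$. Choose
$\beta\in\frac1N\Z$ such that $P_a$ has parameter $2\pi ia\beta$ for $0\ne a\in H$. Then
$z=2\pi i(\alpha\tau+\beta)$ has order $N$ modulo $2\pi i(\Z\tau+\Z)$. The corresponding modular point is
$$\psi_a(x)=e^{a\alpha x}\frac{\vartheta'(0)\vartheta(x+az)}{\vartheta(x)\vartheta(az)},\qquad
\vartheta(x)=2\sinh\frac x2\prod_{j\ge1}(1-q^je^x)(1-q^je^{-x}),$$
with $q=e^{2\pi i\tau}$. As $\tau\to i\infty$, the series $\psi_a$ tends to
$e^{(\nu_a-1/2)x}/(2\sinh(x/2))$ for $a\notin H$, and to
$\frac12(\coth(x/2)+\coth(\pi ia\beta))$ for $0\ne a\in H$. The limit has the given points $P_a$
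and the given $\zeta_a$ for $a\notin H$. On $H$ it has the given slopes, hence the given $\zeta_a$.
\hfill QED\par\medskip

\n{\it Proof of Theorem B.} Let $r\in R_M$ with $\Ell(r)=0$. By $(*)$ and Proposition 5.1, each
$\rho_N(r)$ has coefficients in $J_N[k]$. The ideals $J_2,\dots,J_M$ are nilpotent, so some power
$r^j$ has no polar parts. Then $r^j\in R_1$, and so $r^j=0$. Since $\Ell$ takes values in a field,
its kernel is the nilradical. The polar parts are injective on it by Theorem A.

Conversely, let all the polar parts of $r\in R$ have coefficients in the $J_N[k]$. We claim that
\begin{equation}\label{reg}
\Ell(r)\in\Ell(R_1).
\end{equation}
Subtracting an element of $R_1$ then gives an element of the kernel with the same polar parts,
which finishes the proof.

Let $\Psi_a=\sigma(az)/\sigma(z)^{a^2}\in\Q[\wp,\wp',g_2]$ be the division polynomial. We have
$\Ell(\zeta_a-a\zeta_1)=\Psi'_a/(a\Psi_a)$, and $R$ is generated by $R_1$ and the $\zeta_a$. So
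$\Ell(r)$ is a rational function on $\mathrm{Spec}\,R_1$ with poles only along the divisors
$\Psi_a=0$. On each Weierstrass cubic, $\Psi_a$ vanishes only at $a$-torsion points and at the
singular point. Thus every component of $\Psi_a=0$ dominates the $(g_2,g_3)$-plane. By $(*)$,
$\Ell(r)$ has no pole at a nonzero torsion point of a smooth cubic. It therefore has no polar
divisor, which proves (\ref{reg}). \hfill QED\\

\centerline{\bf \S6 Small Weights and Small Levels, Proof of Theorem C}\medskip

Put $h=\lfloor(N-1)/2\rfloor$. The space $B_{N,1}$ has basis $\zeta_1,\dots,\zeta_h$. The $n$-th
Fourier coefficient of $s_{a/N}$ is $-\sum_{d\mid n}(w^{ad}-w^{-ad})$ for $n\ge1$, with
$w=e^{2\pi i/N}$. By M\"obius and Fourier inversion, these $h$ series are independent. Hence
$J_{N,0}=J_{N,1}=0$. With Theorem B, this proves part (1) and the first sentence of part (4).

The space $B_{N,2}$ is spanned by the products $\zeta_a\zeta_b$ and the $p_a$, with the relations
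$$\mathrm{rel}_t=(\zeta_a+\zeta_b+\zeta_c)^2-p_a-p_b-p_c .$$
Here $t=\{a,b,c\}$ runs over the triples of nonzero residues with sum zero, up to a common sign.
These correspond to the partitions of $N$ into three parts, whose number is the integer
$\|N^2/12\|$ nearest to $N^2/12$.\par\medskip

\n{\bf Lemma 6.1} {\it We have $\dim B_{N,2}=\binom{h+1}2+\lfloor N/2\rfloor-\|N^2/12\|$. For every
$l\ge1$, the map $B_{N,2}\to B_{lN,2}$ induced by $a\mapsto la$ is injective.}\par\medskip

\n{\it Proof.} Both assertions follow from this claim: if $\sum c_t\,\mathrm{rel}_t$ involves only
generators indexed by a subgroup $H$, then $c_t=0$ for all $t\not\subset H$.

Call $\{a,b,-a-b\}$ and $\{a,-b,b-a\}$ adjacent, allowing zero entries for the moment. The pairs
generating a given subgroup $G$ form one orbit under $GL_2(\Z)$, so the triples generating $G$ are
connected by adjacency. A triple $\{0,a,-a\}$ is adjacent only to itself and to $\{a,a,-2a\}$.
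Hence the triples without zero entries remain connected.

If two such triples are adjacent and distinct, then $a\ne\pm b$ and $2a,2b\ne0$. The monomial
$\zeta_a\zeta_b$ then occurs in their two relations with opposite signs, and in no other relation.
So for $G\not\subset H$, the $c_t$ with $t$ generating $G$ are all positive, all negative or all
zero. If they are not always zero, take $G\not\subset H$ maximal with nonzero coefficients, and let
$a$ generate $G$. Only triples generating $G$ contribute to the coefficient of $p_a$. They do so
with one sign, and $\{a,a,-2a\}$ is among them. This is a contradiction. \hfill QED\par\medskip

For $N\ge5$, the ring $B_N$ is generated in weight one. Indeed, modulo the subring generated by the
$\zeta_a$, the relations give $p_2\equiv-2p_1$, $p_3\equiv p_1$ and $-2p_1\equiv p_4\equiv4p_1$. So
$p_1\equiv0$, and then all $p_a\equiv0$. Next $p'_a\equiv p'_b$ whenever $a+b\ne0$, so all
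$p'_a\equiv0$ by oddness. Finally $g_2$ and $g_3$ are given by (\ref{line}).

Let $N\ge5$ be prime. Lemma 6.1 gives
$$\dim B_{N,2}=(N^2+12N-13)/24=\dim M_2(\Gamma_1(N)).$$
By the theorem of Borisov and Gunnells (\cite{BG}, in the form stated in \cite[Theorem 2.1]{BGP}),
the products $s_{a/N}s_{b/N}$ span the direct sum of the Eisenstein series and of the eigenforms
with $L(f,1)\ne0$. This proves part (4).\par\medskip

\n{\bf Proposition 6.2} {\it $J_N=0$ for $N\le17$, and $J_{18,2}\ne0$.}\par\medskip

\n{\it Proof.} For $N=1,2,3,4$ the ring $B_N$ is generated by $(g_2,g_3)$, $(p_1,g_2)$,
$(\zeta_1,p'_1)$ and $(\zeta_1,p_1)$ respectively. Since $g_2$ and $g_3$ are algebraically independent
in $B_N$, it is a polynomial ring.

For $N\ge5$ we have $M_w(\Gamma_1(N))=H^0(X_1(N),L^w)$, where $L$ is a line bundle of degree
$d=\frac{N^2}{24}\prod_{l\mid N}(1-l^{-2})$, the product being over primes. The standard genera $g$
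of $X_1(N)$ and Lemma 6.1 give the following table.
$$\begin{array}{c|cccccccccccccc}
N&5&6&7&8&9&10&11&12&13&14&15&16&17&18\\ \hline
g&0&0&0&0&0&0&1&0&2&1&1&2&5&2\\
d&1&1&2&2&3&3&5&4&7&6&8&8&12&9\\
\dim B_{N,1}&2&2&3&3&4&4&5&5&6&6&7&7&8&8\\
\dim B_{N,2}&3&3&5&5&7&7&10&9&13&12&16&15&20&18
\end{array}$$
In this range $\dim M_w=wd+1-g$ for $w\ge1$. For $N=18$ we get $\dim M_2=17<18$, so $J_{18,2}\ne0$.

Let $N\le17$, $N\ne15$. Then $B_N$ and $M_*$ have the same dimensions in weights one and two.
Moreover $g=0$ or $d\ge2g+2$, so $M_*$ is generated in weight one with quadratic relations
\cite{SD}. The map $B_N\otimes\C\to M_*$ is bijective in weight one, hence surjective, hence bijective
in weight two. Thus the defining quadrics of $M_*$ hold in $B_N\otimes\C$, and the map is an
isomorphism.

For $N=15$, the space $V=B_{15,1}\otimes\C$ is a hyperplane in $M_1$. By the same argument, it
suffices to show that the ring generated by $V$ has quadratic relations and contains $M_2$.

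The map $X_1(15)\to X_0(15)$ has degree four and both curves have genus one, so it is unramified.
Each of the four odd characters modulo $15$ occurs in $M_1$ as the space of sections of a line
bundle of degree two on $X_0(15)$. Just one of them, $\chi$, is primitive, and its part in $V$ is
spanned by $f=\sum\chi(a)\zeta_a$. So $V$ contains the other three parts.

At the cusps in Proposition 5.1 where $H$ has index $3$ or $5$, the value of $\zeta_a$ for a unit $a$
depends only on $a$ modulo that index. As $\chi$ is primitive, $f$ vanishes there. Hence
$\mathrm{div}f=D_1+D_2$, where $D_1,D_2$ are distinct fibers over $X_0(15)$. The $\chi$-part of
$H^0(L-D_i)$ is $\C f$, so $H^0(L-D_i)\subset V$. Counting dimensions,
$f^{-1}V=H^0(D_1)+H^0(D_2)$.

The ring $A=\bigoplus_{i,j\ge0}H^0(iD_1+jD_2)$, graded by $i+j$, is the section ring of the elliptic
scroll $\PP(\mathcal O(D_1)\oplus\mathcal O(D_2))$. Since $\deg D_i=4=2g+2$, it is generated in degree
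one with quadratic relations \cite{Bu,GP}. Multiplication by $f^{i+j}$ maps $A$ onto the ring
generated by $V$. This map kills the difference $t\in A_1$ of the two copies of the constant
function $1$. For $n\ge2$ and $1\le j\le n$, Riemann--Roch gives
$$H^0(nD_1+(j-1)D_2)+H^0((n-j)D_1+jD_2)=H^0(nD_1+jD_2),$$
so $A_n$ maps onto $M_n$. As $A$ is a domain,
$\dim(A/t)_n=4n(n+1)-4n(n-1)=8n=\dim M_n$. So the ring generated by $V$ is $A/t$, which has the
required properties. \hfill QED\par\medskip

By Proposition 2.2, a Chern number as in part (2) is invariant exactly when it factors through
$R_M\subset R$. By Theorem B and Proposition 6.2, $\Ell$ is injective on $R_M$ for $M\le17$. Each
graded piece of $R_M$ has finite dimension, so part (2) follows.

For part (3), take $0\ne b\in J_{18,2}$. Proposition 4.1 and (\ref{reg}) give an element of $R_{18}$
of weight $n$ with zero elliptic genus whose only polar part is $b\,\ep^{2-n}$. \hfill QED\\

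\centerline{\bf \S7 Log-Terminal Varieties, Proof of Theorem D}\medskip

We show that toric threefold singularities realize every residue in $B_{N,2}$. The bookkeeping is a
formal version of the toric form of a two-dimensional fan in \cite{BG}.

Let $M\ge2$, and let $\Lambda$ be an oriented lattice of rank two with a surjection
$a:\Lambda\to\Z/M$. A {\it chain} is a sequence $u_0,\dots,u_{s+1}$ in which each $(u_l,u_{l+1})$ is
a positive basis. Then $u_{l-1}+u_{l+1}=b_lu_l$ for integers $b_l$. Put $\zeta_0=0$, and define the
{\it value} of the chain as
$$\sum\nolimits_{l=1}^s\big(\zeta_{a(u_l)}\zeta_{a(u_{l+1})}-b_lh_l\big)\in B_{M,2}.$$
Here $h_l=\frac12(\zeta_a^2-p_a)$ if $a=a(u_l)\ne0$, and $h_l=p_{a(u_{l+1})}$ otherwise.\par\medskip

\n{\bf Lemma 7.1} {\it The value depends only on the bases $\beta=(u_0,u_1)$ and
$\beta'=(u_s,u_{s+1})$. Writing it as $\langle\beta,\beta'\rangle$, we have
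$\langle\beta,\beta'\rangle+\langle\beta',\beta''\rangle=\langle\beta,\beta''\rangle$.}\par\medskip

\n{\it Proof.} Values add under concatenation. Insert $u_l+u_{l+1}$ between $u_l$ and $u_{l+1}$,
where $1\le l<s$, and let $a,b$ be the labels of $u_l,u_{l+1}$. If $a,b,a+b\ne0$, the value changes by
$-\frac12\mathrm{rel}_{\{a,b,-a-b\}}=0$. Otherwise the three labels are $0$ and two equal to $\pm c$,
and the change is $\zeta_c^2-(\zeta_c^2-p_c)-p_c=0$. Two chains with the same end bases and the same
total angle have a common refinement by such insertions. Finally, the full turn
$u,u',-u,-u',u,u'$ has value zero. \hfill QED\par\medskip

From now on $N\ge5$ is prime and $m=N$. Let $\Pi$ be a parallelogram in $\Z^2$ with vertices
$v,\ v+d,\ v+d+d',\ v+d'$, where
\begin{equation}\label{adm}
d,d'\text{ are primitive},\quad\det(d,d')>0,\quad d'\equiv d,\quad\det(v,d)\not\equiv0\pmod N.
\end{equation}
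The cone over $\Pi\times\{N\}$ in $\Z^3$ has unimodular facets. It defines an isolated log-terminal
toric singularity, and the label of a toric divisor is the last coordinate of its primitive vector.

Choose a projective toric resolution that starts with a star subdivision at an interior ray and
leaves the facets undivided. It has toric divisors $D_i$ with labels $a_i$. Four of them are
noncompact and have label $N$. For each facet $F$, let $w_F$ be the third generator of the maximal
cone containing $F$, and let $a_F$ be its label.

On cubic monomials in the $D_i$ that contain a compact divisor, let $\int$ be the intersection
number. Extend $\int$ to the remaining cubic monomials so that it kills all multiples of the
principal divisor $\sum a_iD_i$. This is possible, since it only prescribes $\int$ on the multiples
of the sum of the four noncompact variables. Put
$$r_\Pi=\int\prod\nolimits_iQ_{a_i}(D_i)\in R.$$
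Let $X_\Pi$ be a projective threefold with this singularity and no other, and $Y$ its resolution.
By (\ref{class}),
$$[X_\Pi]-r_\Pi=[Y,0]-\int\prod\nolimits_iQ_N(D_i).$$
The right side is a polynomial in the coefficients of $\phi_N$, hence a combination of smooth
threefolds. So $r_\Pi$ is a combination of log-terminal threefolds. Also, every $\rho_M(r_\Pi)$ is
independent of $k$, which enters only through $\exp(k\sum a_iD_i)$.

For a vertex $u$ of $\Pi$, the map $(w,a)\mapsto w-au/N$ identifies $\Z^3/\Z(u,N)$ with
$\Lambda_u=\Z^2+\Z u/N$. The labels modulo $N$ give a surjection $\Lambda_u\to\Z/N$ with kernel
$\Z^2$. This labelled lattice depends only on $u$ modulo $N$. The fan of the divisor belonging to $u$
is a chain in $\Lambda_u$; call its end bases $\beta_u$ and $\beta'_u$.\par\medskip

\n{\bf Lemma 7.2} {\it For $M\ne1,N$, the series $\rho_M(r_\Pi)$ has no pole. For some $c\in\Q$, the
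polar part of $\rho_N(r_\Pi)$ is
$$\frac c{\ep^3}+\frac1{N^2}\sum_F\Big(\frac{\zeta_{a_F}}{\ep^2}-\frac{a_Fp_{a_F}}{\ep}\Big)
+\frac1{N\ep}\sum_u\langle\beta_u,\beta'_u\rangle .$$}

\n{\it Proof.} Let $M\ge2$, and call $D_i$ marked if $M\mid a_i$. Only terms of weight at most two in
$B_M$ enter the polar part, so we may use (\ref{low}). Three marked divisors never meet, since the
generators of a maximal cone form a basis. So $\ep^{-3}$ arises only from monomials in the
noncompact divisors, and only for $M=N$. These monomials give no other polar terms.

Let $i,j$ run over marked indices and $l,l'$ over unmarked ones. The coefficient of $\ep^{-2}$ is
$\sum_{i<j}\sum_l\zeta_{a_l}D_iD_jD_l/(a_ia_j)$, and that of $\ep^{-1}$ is
$$\sum_i\frac{D_i}{a_i}\Big(\sum_{l<l'}\zeta_{a_l}\zeta_{a_{l'}}D_lD_{l'}
+\sum_l\frac{\zeta_{a_l}^2-p_{a_l}}2D_l^2\Big)
-\sum_{i<j}\sum_l\frac{a_lp_{a_l}}{a_ia_j}D_iD_jD_l .$$
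A compact curve $D_i\cap D_j$ meets two further divisors $D_l,D_{l'}$, and
$$a_l+a_{l'}=-a_i\,D_i^2D_j-a_j\,D_iD_j^2\equiv0\pmod M.$$
So it contributes nothing to $\ep^{-2}$, and it contributes
$p_{a_l}(D_iD_j^2/a_i+D_i^2D_j/a_j)$ to the last sum, sign included. The noncompact curves come from
the facets. They are marked only for $M=N$, and they give the terms indexed by $F$.

What remains in the coefficient of $\ep^{-1}$ is the sum, over marked $i$, of $1/a_i$ times the value
of the fan of $D_i$. For compact $D_i$ the chain is closed, so its value is zero by Lemma 7.1.
\hfill QED\par\medskip

Consider the combinations of smooth threefolds and of the $X_\Pi$ whose elliptic genus is
independent of $k$ and whose only polar part is $b\,\ep^{-1}$, at level $N$. The elements $b$ that
occur form a subspace $U\subset B_{N,2}$.\par\medskip

\n{\bf Proposition 7.3} {\it $U=B_{N,2}$.}\par\medskip

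\n{\it Proof.} Let $\Gamma_u\subset SL_2(\Z)$ be the stabilizer of a nonzero vector $u$ modulo $N$.
It acts on $\Lambda_u$ preserving labels. By Lemma 7.1,
$\Theta_u(\gamma)=\langle\beta,\gamma\beta\rangle$ is independent of $\beta$ and is a homomorphism
$\Gamma_u\to B_{N,2}$. We have $\Theta_{gu}(g\gamma g^{-1})=\Theta_u(\gamma)$ for $g\in SL_2(\Z)$.

Fix $\gamma\in\Gamma(N)$ and classes $v,d$ modulo $N$ with $\det(v,d)\ne0$. Choose a primitive lift $d'$
of $d$. Since $\gamma d'\ne-d'$, there is an open cone of vectors having positive determinant with both
$d'$ and $\gamma d'$. Every open cone contains primitive vectors in each nonzero class modulo $N$.
So we can lift $d$ in such a way that $\Pi=(v,d,d')$ and $\Pi'=(v,d,\gamma d')$ both satisfy
(\ref{adm}).

Each side of $\Pi'$ is the image of the corresponding side of $\Pi$ under a map $x\mapsto gx+Nt$ with
$t\in\Z^2$. Here $g=1$ for the sides parallel to $d$, and $g=\gamma$ for the other two. This map
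extends to the automorphism $(x,a)\mapsto(gx+at,a)$ of $\Z^3$, which preserves labels and induces $g$
on the lattices $\Lambda_u$.

We may assume that these automorphisms match the vectors $w_F$ of the two resolutions. Indeed,
corresponding vectors differ by an integer combination of the two generators of the facet. First
blow up fixed points to make the four $w_F$ distinct. Blowing up an invariant curve then adds either
generator of $F$ to $w_F$ without changing the other three.

The facet terms in Lemma 7.2 now cancel in $r_{\Pi'}-r_\Pi$. At each vertex, one end basis is
unchanged and the other is moved by $\gamma$. It is the last basis at $v$ and $v+d+d'$, and the
first at the other two vertices. The term in $\ep^{-3}$ can be removed using $p'_N$, a combination of
smooth threefolds whose only polar part is $-2(N\ep)^{-3}$. Hence
$$\Theta_v(\gamma)-2\Theta_{v+d}(\gamma)+\Theta_{v+2d}(\gamma)\in U .$$
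So, modulo $U$, the function $j\mapsto\Theta_{v+jd}(\gamma)$ is affine and periodic, and therefore
constant. It follows that $\Theta_u|_{\Gamma(N)}$ is independent of $u$ modulo $U$. It is then invariant
under conjugation by $SL_2(\Z)$, and it vanishes modulo $U$ because $H^1(SL_2(\Z),\Q)=0$. Since
$\Gamma(N)$ has finite index in $\Gamma_u$, we get $\Theta_u(\Gamma_u)\subset U$.

Thus $U$ contains the value of every chain whose end bases have the same labels. For nonzero $a,b$,
take a chain with labels $a,b,a,b$. Its value is
$$2\zeta_a\zeta_b-\tfrac12b_1(\zeta_b^2-p_b)-\tfrac12b_2(\zeta_a^2-p_a),$$
where $b_1,b_2$ are any integers with $b_1b\equiv2a$ and $b_2a\equiv2b$ modulo $N$. Varying them by
multiples of $N$ shows that $\zeta_a\zeta_b\in U$. These products span $B_{N,2}$.
\hfill QED\par\medskip

\n{\it Proof of Theorem D.} Take $N=67$. The quotient of $X_0(67)$ by the Fricke involution has genus
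two, so two newforms have odd functional equation. By Theorem C, $\dim J_{N,2}\ge2$. Proposition 7.3
gives two combinations of threefolds with independent residues in $J_{N,2}$ and no other polar parts.
By (\ref{reg}), their elliptic genera are elements of weight three in $\Ell(R_1)$. They are
independent of $k$, so both are multiples of $\wp'(z)$. Some combination $r$ of the two therefore has
$\Ell(r)=0$ and $\rho_N(r)=b\,\ep^{-1}+O(1)$, with $0\ne b\in B_{N,2}$.

Since $[\PP^1]=2\zeta_N$, the element $r_n=r\,[\PP^1]^{n-3}$ has zero elliptic genus, and the
coefficient of $\ep^{2-n}$ in $\rho_N(r_n)$ is a nonzero multiple of $b$.

Replacing $m$ by $lm$ multiplies all labels by $l$. By (\ref{rho}), the genus $\rho_{lN}$ for the new
index restricts to $\rho_N$, followed by $B_N\to B_{lN}$ and $(k,\ep)\mapsto(lk,l\ep)$. By Lemma 6.1,
$r_n$ remains nonzero for every $l$. So it is nonzero in the direct limit of the rings $R$ over all
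indices. A linear functional on this limit that does not kill $r_n$ is the required Chern number. To
obtain $X$ and $X'$, clear denominators in $r_n$ and separate the positive and negative terms.
\hfill QED\par\medskip

\n{\bf Remark 7.4} (What remains open) For $N\ge18$ the ideal $J_N$ can be computed from the finite
presentation (\ref{line}), but we have no closed formula for it in weights above two. We have not
classified the numbers that are invariant only among varieties without boundary, and we do not know
whether Theorem D holds with Gorenstein singularities. Proposition 2.2 rests on weak factorization,
so nothing is claimed in positive characteristic.

\end{document}
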